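\documentclass[11pt]{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Out}{Out}

\begin{document}

\title[Groups with no embedding into spaces of nontrivial type]
{Discrete groups with no coarse embedding into a Banach space of
nontrivial type}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We construct a finitely presented group which has no coarse embedding
into any Banach space of nontrivial type, and in particular none into
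a uniformly convex space. There is also a residually finite example
on two generators. The construction is elementary and needs neither
small cancellation nor graphs of large girth: expanders appear as
finite orbits inside groups of polynomial transformations over the
field with two elements. As an application we show that, for one fixed
group, the reduced crossed product remains non-exact when the regular
representation is given coefficients in an arbitrary Banach space of
nontrivial type.
\end{abstract}

\maketitle

\section{Introduction}

A crossed product by a discrete group $G$ depends on a choice of norm,
and much of the theory is concerned with controlling the possible
choices. Echterhoff and Quigg \cite{eq} showed that each coaction of
$G$ is dual to a crossed product lying between the full and the
reduced one. They also reduced amenability of Fell bundles, in the
sense of Exel \cite{exel}, to the equality of these two crossed
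products for an action. The most general tools for dealing with all
such completions at once come from the large-scale geometry of $G$. If
$G$ is exact, then its translation action on $\ell^\infty(G)$ is
amenable, and $G$ embeds coarsely into Hilbert space \cite{oz,yu}. The
embedding alone makes the Baum--Connes assembly map injective for all
reduced crossed products by $G$ \cite{sty}, hence for all intermediate
and full ones.

Gromov \cite{gro} found groups with no coarse embedding into Hilbert
space (see also \cite{ad,osa,osa:rf}), and this led to a search for
larger targets. Every finitely generated group embeds coarsely into a
reflexive Banach space \cite{bg}. Kasparov and Yu \cite{ky1} proved
injectivity of the coarse assembly map for metric spaces of bounded
geometry which embed into a \emph{uniformly convex} space, which made
it important to know whether such an embedding always exists. For
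general metric spaces Lafforgue \cite{laf1,laf2} showed that it does
not: there are expanders which embed into no Banach space of
nontrivial type. Mendel and Naor \cite{mn} gave a second construction
of such \emph{super-expanders}.

For groups the question has, to our knowledge, remained open. The
small cancellation method of \cite{gro,ad,osa} needs expanders whose
girth is comparable to their diameter, whereas the graphs of
\cite{laf1,laf2,mn} have short cycles. That method does exclude every
space for which \emph{all} expanders are obstructions. These include
Pisier's uniformly curved spaces \cite{pis:mem} and, by the recent
work \cite{bglmps}, the spaces with Property~(H) of \cite{ky2}. As far
as we can see, the recent counterexamples to injectivity of assembly
do not settle the matter either. The one in \cite{oai:coarse} is a
union of finite graphs rather than a group, and the one in
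\cite{oai:inj} concerns the equivariant assembly map, which is not the
map treated in \cite{ky1}.

In this paper we answer the question. We prove in
Theorem~\ref{thm-main} that there is a finitely presented group, and
also a residually finite group on two generators, which embeds
coarsely into no Banach space of nontrivial type. This is the full
class of spaces covered by Lafforgue's theorem. More precisely, we
construct finitely generated residually finite groups $G_n$ such that,
for each space $E$ of nontrivial type and all large $n$, the Cayley
graph of $G_n$ contains a sequence of expanders with respect to $E$
(Theorem~\ref{thm-expanders}).

The idea is to let an auxiliary group $\Gamma$ act on a group by right
multiplications which depend on the current point, through a function
that we call a \emph{control}. Any two of the generating subgroups of
$\Gamma$ then act as a Heisenberg group over matrices or commute, and
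this makes every finite orbit an expander. We define $G_n$ by a family
of iterated integrals, with one integrand for each control. That
integrand vanishes along the orbit of its control. If it occurs with
bounded gaps in all the integrals, the orbit becomes finite. The
difficulty is to do this for infinitely many controls without
collapsing the group. It is overcome by using expansion a second time:
on a finite orbit, the functions involved have no zero divisors.

Several ingredients come from earlier work. Deducing a spectral gap
from angles between finite subgroups goes back to Dymara and
Januszkiewicz \cite{dj} and to Ershov and Jaikin-Zapirain \cite{ej1},
and its Banach space form is due to Oppenheim \cite{opp}. The use of
Heisenberg groups in spaces of nontrivial type is Lafforgue's
\cite{laf2}. Cyclic systems of polynomial transvections with
property~(T) were studied by Caprace and Kassabov \cite{ck}. Our
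integrals are discrete versions of those of Chen \cite{chen}. The plan
of making a list of subgroups finite in a residually finite quotient
was suggested by \cite{ej2}, although our method is different. We
prove all the estimates that we use.

Finally, we return to crossed products. Letting
$\ell^\infty(G)$ and $G$ act on $\ell^2(G;E)$ instead of $\ell^2(G)$
enlarges the reduced norm, and so might be expected to remove the
ghost projections which witness non-exactness in \cite{hls}. We show
in \S\ref{appl} that for our residually finite group no space $E$ of
nontrivial type achieves this.

\section{Preliminaries}
\label{prelim}

Banach spaces may be real or complex. For $1<p\le 2$, a Banach space
$E$ has \emph{type $p$ with constant $\tau$} if
\[
\Bigl(\mathbb E\,\Bigl\|\sum_l\eps_l\xi_l\Bigr\|^2\Bigr)^{1/2}
\le \tau\Bigl(\sum_l\|\xi_l\|^p\Bigr)^{1/p}
\]
for all finite families in $E$, where the $\eps_l$ are independent
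random signs. It has \emph{nontrivial type} if this holds for some $p$
and $\tau$. Uniformly convex spaces have nontrivial type (see
\cite{pis:book}). By Minkowski's inequality, $\ell^2(Y;E)$ has type
$p$ with the same constant as $E$, for every set $Y$.

A map $h$ from a countable group $H$ to $E$ is a \emph{coarse
embedding} if $\sup_x\|h(xs)-h(x)\|<\infty$ for each $s\in H$, and the
set $\{x^{-1}y:\|h(x)-h(y)\|\le R\}$ is finite for each $R$. For
finitely generated groups this is the usual notion for the word
metric.

We start with two estimates for averaging operators. The first is in
the spirit of \cite{laf2}, and the second is a special case of the
criterion in \cite{opp}, with explicit constants.

\begin{lem}
\label{lem-pauli}
Given $p$ and $\tau$, there are $s\in\mathbb N$ and $\theta<1$ with
the following property. Let $\alpha_1,\dots,\alpha_n,\beta_1,\dots,
\beta_n$ be linear isometries with square $1$ of a space of type $p$
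with constant $\tau$. Suppose that $\alpha_l\beta_l=-\beta_l\alpha_l$
for all $l$ and that all other pairs commute. Then
\[
\Bigl\|\prod_{l=1}^n\frac{1+\alpha_l}2\,
\prod_{l=1}^n\frac{1+\beta_l}2\Bigr\|\le\theta^{\lfloor n/s\rfloor}.
\]
\end{lem}

\begin{proof}
Choose $s$ with $\tau s^{1/p}\le s-1$, and put $\theta=1-2^{-s}$.
Operators with different indices commute, so by splitting the indices
into blocks we may assume that $n=s$. Let $v$ be a vector in the unit
ball fixed by all $\beta_l$. There are signs with
$\|\sum_l\eps_l\alpha_lv\|\le s-1$. If $\beta$ is the product of the
$\beta_l$ for which $\eps_l=-1$, then
\[
\beta\prod_l\frac{1+\alpha_l}2\,v=2^{-s}\prod_l(1+\eps_l\alpha_l)\,v .
\]
The last product expands into $2^s$ vectors of norm at most $1$, and
$s$ of them have a sum of norm at most $s-1$. Since $\beta$ is an
isometry, the result follows.
\end{proof}

\begin{lem}
\label{lem-angles}
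Let $H_1,\dots,H_4$ be groups of linear isometries of a Banach space,
any two of which generate a finite group. Let $P_i$ and $P_{ij}$ be
the averages over $H_i$ and $\langle H_i,H_j\rangle$, and suppose that
$\|P_iP_j-P_{ij}\|\le 1/100$ for all $i\ne j$. Put
\[
W=P_4P_3P_2P_1\quad\text{and}\quad d(v)=\max_i\|v-P_iv\|.
\]
Then $W^kv$ converges to a vector $v_\infty$ fixed by all $H_i$, and
$\|W^kv-v_\infty\|\le 8\cdot 2^{-k}d(v)$ for all $k\ge0$.
\end{lem}

\begin{proof}
Write $d_i(v)=\|v-P_iv\|$. Fix $i\neq j$ and put $w=v-P_{ij}v$. Then
$P_{ij}w=0$, $d_i(w)=d_i(v)$ and $d_j(w)=d_j(v)$. Therefore
\[
\|w\|\le\|w-P_iw\|+\|P_i(w-P_jw)\|+\|P_iP_jw\|
\le 2d(v)+\|w\|/100,
\]
so $\|w\|\le 3d(v)$. It follows that
$\|[P_i,P_j]v\|=\|[P_i,P_j]w\|\le 0.06\,d(v)$, and hence
\[
d_i(P_jv)\le d_i(v)+0.06\,d(v),\qquad d_j(P_jv)=0 .
\]
In particular $d(P_jv)\le1.06\,d(v)$. When the four factors of $W$ are
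applied in turn, each $d_i$ is made zero once and afterwards increases
at most three times. Thus
$d(Wv)\le 3(0.06)(1.06)^3d(v)\le d(v)/2$. Moreover
$\|v-Wv\|\le\sum_id_i(v)\le4d(v)$. Summing the geometric series
completes the proof.
\end{proof}

We now introduce the groups and functions used in the construction.
They depend on an integer $n$. Let $L=\F_2^n$ and $M=\End(L)$, and let
$T$ be the space of bilinear maps $L\times L\to L$. We regard $M$ and
$T$ as additive groups. Put $U_1=M\times T$, let $U_2,U_3,U_4$ be
three copies of $M$, and form the free product
\[
\Lambda=U_1*U_2*U_3*U_4,
\]
with the finite generating set $S=U_1\cup U_2\cup U_3\cup U_4$.

A function $F\colon\Lambda\to L$ is \emph{of kind $i$} if
$F(xu)=F(x)$ whenever $u\in U_j$ and $j\ne i$. We consider the
following equations, in which $a$, $b$, $c$ and $\psi$ are of kinds
$1$, $2$, $3$ and $4$ respectively:
\begin{align}
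a\bigl(x(m,t)\bigr)&=a(x)+m\,c(x)+t\bigl(\psi(x),c(x)\bigr)
&&\text{for }(m,t)\in U_1,\label{eq-1}\\
b(xm)&=b(x)+m\,a(x)&&\text{for }m\in U_2,\label{eq-2}\\
c(xm)&=c(x)+m\,b(x)&&\text{for }m\in U_3,\label{eq-3}\\
\psi(xm)&=\psi(x)+m\,b(x)&&\text{for }m\in U_4.\label{eq-4}
\end{align}
If \eqref{eq-1} holds, we call $c$ and $\psi$ the \emph{parents} of
$a$. In the same way each of the other equations specifies one parent
of the function on its left side.

Given parents of the right kinds and a value at the identity, each
equation has exactly one solution. Uniqueness follows by induction on
word length. For existence in \eqref{eq-1}, say, let $(m,t)\in U_1$
act on $\Lambda\times L$ by
\[
(x,\xi)\mapsto\bigl(x(m,t),\ \xi+mc(x)+t(\psi(x),c(x))\bigr),
\]
and let the other factors act on the first coordinate only. This is a
right action of $U_1$, because $c$ and $\psi$ are $U_1$-invariant. We
obtain an action of the free product $\Lambda$, and its orbits are the
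graphs of the solutions.

\begin{defn}
A \emph{system} $\A$ is the disjoint union of four sets
$\A_1,\dots,\A_4$, where $\A_i$ consists of functions of kind $i$,
such that every member has parents in $\A$. A \emph{control} is a
function of kind $4$ which belongs to some finite system.
\end{defn}

Fix parents for the members of a system $\A$, and define
\[
V_\A=L^{\A},\qquad \sigma_\A\colon\Lambda\to V_\A,\quad
\sigma_\A(x)=(F(x))_{F\in\A}.
\]
Reading \eqref{eq-1}--\eqref{eq-4} as rules for changing coordinates
gives a right action of $\Lambda$ on $V_\A$, in which $U_i$ changes
only the coordinates of kind $i$. By construction,
\begin{equation}
\label{eq-state}
\sigma_\A(gx)=\sigma_\A(g)\cdot x\qquad\text{for all }g,x\in\Lambda.
\end{equation}
We write ${}^gF(x)=F(gx)$ for the \emph{translates} of $F$. By
\eqref{eq-state}, a member of a finite system has only finitely many
translates. Translates of systems and unions of systems are again
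systems.

The auxiliary group is
\[
\Gamma=\Gamma_1*\Gamma_2*\Gamma_3*\Gamma_4,\qquad
\Gamma_1=T,\quad \Gamma_i=U_i\ \text{ for } i=2,3,4.
\]
Each function $\phi$ of kind $4$ defines a right action $\bullet$ of
$\Gamma$ on the set $\Lambda$. The last three factors act by right
multiplication, and $t\in T$ acts by
\[
x\bullet t=x\,\bigl(t(\phi(x),\cdot\,),\,t\bigr).
\]
This is an action of $T$, since $\phi$ is $U_1$-invariant. If $a$ has
parents $c$ and $\psi$, then
\begin{equation}
\label{eq-control}
a(x\bullet t)=a(x)+t\bigl(\phi(x)+\psi(x),\,c(x)\bigr).
\end{equation}
When $\phi\in\A_4$, the same formulas, with the coordinate $v_\phi$ in
place of $\phi(x)$, define an action of $\Gamma$ on $V_\A$ for which
$\sigma_\A$ is equivariant. We call these actions \emph{controlled by
$\phi$}.

If $Y$ is a finite $\Gamma$-orbit, then $\Gamma$ acts by isometries on
$\ell^2(Y;E)$. We write $P_i$ for the average over $\Gamma_i$,
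$W=P_4P_3P_2P_1$, and $\bar f$ for the mean value of
$f\in\ell^2(Y;E)$.

\begin{prop}
\label{prop-gap}
For every Banach space $E$ of nontrivial type there is an integer
$n(E)$ such that the following holds for $n\ge n(E)$. If $\A$ is a
system, $\phi\in\A_4$, and $Y\subseteq V_\A$ is a finite orbit for the
action controlled by $\phi$, then
\[
\|W^kf-\bar f\|\le 8\cdot2^{-k}\max_i\|f-P_if\|
\]
for all $f\in\ell^2(Y;E)$ and $k\ge0$.
\end{prop}

\begin{proof}
We verify the hypothesis of Lemma~\ref{lem-angles}. The actions of
$\Gamma_3$ and $\Gamma_4$ commute, so $P_3P_4=P_4P_3=P_{34}$.

Each of the other five pairs can be ordered as $(i,j)$ in such a way
that the increments produced by $\Gamma_i$ are linear in the
coordinates of kind $j$, while those produced by $\Gamma_j$ involve
neither kind $i$ nor kind $j$. For $\alpha\in\Gamma_i$ and
$\beta\in\Gamma_j$, the commutator $\alpha\beta\alpha\beta$ therefore
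changes only the coordinates of kind $i$. Its increment is found by
substituting the increment of $\beta$ into that of $\alpha$. It
depends only on a composite $z=\alpha\circ\beta$, which lies in $Z=M$
or $Z=T$:
\[
\begin{array}{c|c|c}
(i,j)&z=\alpha\circ\beta&\text{increment}\\ \hline
(2,1)&\alpha\,\beta(\cdot\,,\cdot)&z(v_\phi+v_\psi,\,v_c)\\
(3,2),\ (4,2)&\alpha\beta&z\,v_a\\
(1,3)&\alpha(\cdot\,,\beta\,\cdot)&z(v_\phi+v_\psi,\,v_b)\\
(1,4)&\alpha(\beta\,\cdot\,,\cdot)&z(v_b+v_{b'},\,v_c)
\end{array}
\]
Here $a,b,c,\psi$ denote the appropriate parents and grandparents of
the coordinate being changed, and $b'$ is the parent of $\phi$.

The last column defines an action of the whole group $Z$. Its
increments involve neither kind $i$ nor kind $j$, so it commutes with
$\Gamma_i$ and $\Gamma_j$. The composites span $Z$, so $Z$ acts as the
commutator subgroup of the group generated by $\Gamma_i$ and
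$\Gamma_j$. This group is thus finite, and $P_{ij}=P_iP_jP_Z$, where
$P_Z$ is the average over $Z$.

Let $z_1,\dots,z_N$ be the standard basis of $Z$, so that $N\le n^3$.
Then
\[
1-P_Z=\sum_{r=1}^N\frac{1-z_r}2\prod_{r'<r}\frac{1+z_{r'}}2 ,
\]
and consequently
\[
\|P_iP_j-P_{ij}\|\le\sum_{r=1}^N
\bigl\|P_iP_j|_{\ker(1+z_r)}\bigr\|.
\]
Fix $z=z_r$. The composite $\alpha\circ\beta$ is a contraction over
one index $l\in\{1,\dots,n\}$. Hence there are standard basis elements
$\alpha_l\in\Gamma_i$ and $\beta_l\in\Gamma_j$ with
$\alpha_l\circ\beta_{l'}=\delta_{ll'}z$. For example, a matrix unit
$e_{xy}$ equals $e_{xl}e_{ly}$ for every $l$. On the invariant
subspace $\ker(1+z)$ these elements satisfy the assumptions of
Lemma~\ref{lem-pauli}. Since
\[
P_iP_j=P_i\prod_l\frac{1+\alpha_l}2\prod_l\frac{1+\beta_l}2\,P_j ,
\]
we obtain $\|P_iP_j-P_{ij}\|\le n^3\theta^{\lfloor n/s\rfloor}$, where
$s$ and $\theta$ depend only on $E$. The same argument applies to
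$P_jP_i$.

Choose $n(E)$ so that this bound is at most $1/100$ for all
$n\ge n(E)$. The limit provided by Lemma~\ref{lem-angles} is
$\Gamma$-invariant, hence constant on $Y$. It equals $\bar f$, because
$W$ preserves mean values.
\end{proof}

From now on we assume that $n\ge n_0:=\max\{8,n(\R)\}$. The next
argument is the usual proof that an expander code has large distance
(compare \cite{ss}).

\begin{cor}
\label{cor-majority}
Let $Y$ be as in Proposition~\ref{prop-gap}, let $i\in\{3,4\}$, and
let $F\colon Y\to L$ be a finite sum of coordinates of kind $i$. If
$F$ is not identically zero, then $F\ne0$ on more than half of $Y$.
\end{cor}

\begin{proof}
Let $f$ be the indicator function of $D=\{F\ne0\}$. Then $P_jf=f$ for
$j\ne i$. For $m\in\Gamma_i$ we have $F(y\bullet m)=F(y)+mB(y)$, where
$B$ is a sum of coordinates of kind $2$. So on each $\Gamma_i$-orbit,
$F$ is either constant or equidistributed in $L$. It follows that
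$\|f-P_if\|^2\le2^{-n}|D|$. Proposition~\ref{prop-gap}, with $E=\R$
and $k=0$, gives
\[
|D|\,\bigl(1-|D|/|Y|\bigr)=\|f-\bar f\|^2\le 64\cdot2^{-n}|D| .
\]
As $D\ne\emptyset$ and $n\ge8$, we get $|D|\ge\frac34|Y|$.
\end{proof}

\section{The non-embedding theorem}
\label{main}

We first place expanders inside quotients of $\Lambda$. We keep the
notation $S$ for the image of the generating set in such a quotient.

\begin{thm}
\label{thm-expanders}
For each $n\ge n_0$ there are a residually finite quotient $G_n$ of
$\Lambda$ and finite subsets $Y_1,Y_2,\dots$ of $G_n$, with
$|Y_i|\to\infty$, which have the following property. If $E$ has
nontrivial type and $n\ge n(E)$, then
\[
\sum_{y\in Y_i}\|f(y)-\bar f\|^2\le
64\sum_{\substack{y\in Y_i,\ s\in S\\ ys\in Y_i}}\|f(y)-f(ys)\|^2
\]
for every $i$ and every $f\colon Y_i\to E$.
\end{thm}

For a control $\phi$, let $X_\phi\subseteq\Lambda$ be the orbit of the
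identity under the action controlled by $\phi$. Write $\psi\sim\phi$
if the control $\psi$ agrees with $\phi$ on $X_\phi$. In that case the
two actions agree on $X_\phi$, so $X_\psi=X_\phi$. Thus $\sim$ is an
equivalence relation.

\begin{defn}
A \emph{word} is a nonempty finite sequence $w=\psi_1\cdots\psi_m$ of
controls, called its \emph{letters}. A \emph{solution} of $w$ is a
sequence of functions
\[
c_0,\quad a_1,b_1,c_1,\quad\dots,\quad a_m,b_m,c_m,\quad\omega
\]
with the following properties. The function $c_0$ is constant. The
function $a_l$ is of kind $1$, with parents $c_{l-1}$ and $\psi_l$.
The function $b_l$ is of kind $2$, with parent $a_l$, and $c_l$ is of
kind $3$, with parent $b_l$. Finally, the \emph{output} $\omega$ is of
kind $4$, with parent $b_m$. We write $\Out(w)$ for the set of outputs
of solutions of $w$.
\end{defn}

A solution is determined by its values at the identity, which we call
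its \emph{initial values}, and these may be prescribed freely. The
equations are linear in the unknown functions, so $\Out(w)$ is a
finite vector space over $\F_2$. It contains the constants. The
members of a solution, together with finite systems containing the
letters and with the zero functions, form a finite system. Hence
outputs are controls. Translating a solution of $w$ by $g$ gives a
solution of the word ${}^gw={}^g\psi_1\cdots{}^g\psi_m$.

\begin{lem}
\label{lem-words}
Let $\phi$ be a control and $w=\psi_1\cdots\psi_m$ a word.
\begin{enumerate}
\item If $w'$ is a final segment of $w$, then
$\Out(w')\subseteq\Out(w)$.
\item The restriction of a solution of $w$ to $X_\phi$ depends only on
its initial values and on the restrictions of the letters to $X_\phi$.
\item Suppose that $\psi_l=\phi$. For every solution of $w$, the
functions $a_l,b_l,c_l,\dots,\omega$ agree on $X_\phi$ with the
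corresponding members of a solution of $\psi_l\cdots\psi_m$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), extend a solution of $w'$ to the left by zero functions.

For (2), consider the increment of a member of the solution along one
step $x\mapsto x\bullet\gamma$, with $\gamma$ in a factor of $\Gamma$.
By \eqref{eq-2}--\eqref{eq-4} and \eqref{eq-control}, it is determined
by $\gamma$ and by the values at $x$ of $\phi$ and of the parents. Now
use induction along the solution, and along paths in $X_\phi$.

For (3), equation \eqref{eq-control} shows that $a_l$ is constant on
$X_\phi$. Take the solution of $\psi_l\cdots\psi_m$ which begins with
the constant $0$ and otherwise has the same initial values as the
given one. Its function of kind $1$ in the first position is the
constant $a_l(1)$, and the induction used for (2) applies to the
remaining functions.
\end{proof}

Part (3) says that a letter equal to $\phi$ erases everything before
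it, as seen from $X_\phi$. The next proposition says that letters
inequivalent to $\phi$ never do so. We write $w^r$ for the
concatenation of $r$ copies of $w$, and
\[
\delta(w,\phi)=\dim_{\F_2}\bigl(\Out(w)|_{X_\phi}\bigr).
\]

\begin{prop}
\label{prop-growth}
If no letter of $w$ is equivalent to $\phi$, then
$\delta(w^r,\phi)\to\infty$ as $r\to\infty$.
\end{prop}

\begin{proof}
Write $w^r=\psi_1\cdots\psi_m$. Take the solution in which $c_0$ is a
fixed nonzero constant and all other initial values are zero, and let
$\omega_r$ be its output.

We claim that no member of this solution vanishes identically on
$X_\phi$. Let $\B$ be a finite system containing the solution, the
letters and $\phi$. Then $Y=\sigma_\B(X_\phi)$ is a finite orbit for
the action controlled by $\phi$. Suppose that $c_{l-1}$ is not
identically zero on $X_\phi$. Neither is $\phi+\psi_l$, by assumption.
By Corollary~\ref{cor-majority}, each of these two functions is
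nonzero on more than half of $Y$. So there is a point $x\in X_\phi$
where both are nonzero. Choose $t\in T$ with
\[
t\bigl(\phi(x)+\psi_l(x),\,c_{l-1}(x)\bigr)\ne0 .
\]
By \eqref{eq-control}, $a_l$ is not constant on $X_\phi$. Applying
\eqref{eq-2} at a point where $a_l\ne0$ shows that $b_l$ is not
constant on $X_\phi$. In the same way $c_l$ is not constant there, nor
is $\omega_r$ when $l=m$. The claim follows by induction.

On the other hand, the $k$-th function in the list
$a_1,b_1,c_1,a_2,\dots,a_m,b_m,\omega_r$ vanishes on all elements of
$S$-length less than $k$. This follows by induction on $k$, since its
initial value is zero and its increments are linear in the preceding
function. Thus $\omega_r$ vanishes on larger and larger balls as
$r\to\infty$. The restrictions $\omega_r|_{X_\phi}$ are nonzero, so
infinitely many of them are distinct. The spaces
$\Out(w^r)|_{X_\phi}$ increase with $r$ by Lemma~\ref{lem-words}(1),
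and their dimensions therefore tend to infinity.
\end{proof}

We now choose the controls. We construct finite translation-invariant
sets $\Phi_0\subseteq\Phi_1\subseteq\cdots$ of controls, and words
$w_j$ whose set of letters is exactly $\Phi_j$, such that
\begin{equation}
\label{eq-count}
\sum_{[\psi]\in\Phi_j/\sim}2^{-\delta(w_j,\psi)}\le 1-2^{-j-1}.
\end{equation}
Let $\Phi_0=\{0\}$, and let $w_0$ consist of the single letter $0$.
Then \eqref{eq-count} holds because $\Out(w_0)$ contains the
constants.

Suppose that $\Phi_j$ and $w_j$ have been chosen. The outputs of $w_j$
equivalent to a given $\psi$ lie in one fiber of the restriction map
to $X_\psi$. They therefore make up a proportion at most
$2^{-\delta(w_j,\psi)}$ of $\Out(w_j)$. By \eqref{eq-count} we can
choose
\[
\phi_{j+1}\in\Out(w_j)\quad\text{equivalent to no member of }\Phi_j .
\]
Let $\psi_1,\dots,\psi_N$ be its translates, and put
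$\Phi_{j+1}=\Phi_j\cup\{\psi_1,\dots,\psi_N\}$. By
Proposition~\ref{prop-growth} there is $r\ge1$ such that
\[
\delta(w_j^r,\psi_k)\ge j+2+\log_2N
\]
for each $\psi_k$ which is equivalent to no member of $\Phi_j$. Define
\begin{equation}
\label{eq-word}
w_{j+1}=w_j^r\,\psi_1\,w_j^r\,\psi_2\,\cdots\,w_j^r\,\psi_N\,w_j^r .
\end{equation}
This word ends with $w_j^r$, and hence with $w_j$. By
Lemma~\ref{lem-words}(1), the old terms in \eqref{eq-count} do not
increase, and the new ones contribute at most $2^{-j-2}$. So
\eqref{eq-count} holds for $j+1$. We also record that
\begin{equation}
\label{eq-large}
\delta(w_i,\phi_i)\ge i+1\qquad\text{for all }i\ge1 .
\end{equation}

Let $\A$ consist of all members of all solutions of the words
${}^gw_j$, where $j\ge0$ and $g\in\Lambda$. Every letter of these
words is either $0$ or a translate of some $\phi_i\in\Out(w_{i-1})$,
and so belongs to $\A_4$. Thus $\A$ is a translation-invariant system,
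and each of its members has finitely many translates.

\begin{prop}
\label{prop-finite}
Fix $i\ge1$, and let $\ell$ be the length of $w_i$. Let $C$ be the set
of outputs of words of length at most $\ell$ with letters in $\Phi_i$.
Let $\B^{(i)}$ consist of all members of all solutions of words of
length at most $2\ell+1$ with letters in $C$. Then $\B^{(i)}$ is a
finite system containing $\phi_i$, and every member of $\A$ agrees on
$X_{\phi_i}$ with a member of $\B^{(i)}$.
\end{prop}

\begin{proof}
The set $C$ is finite, and $\Phi_i\subseteq C$ by the choice of
$\phi_1,\dots,\phi_i$. It follows that $C\subseteq\B^{(i)}$, and that
$\B^{(i)}$ is a finite system containing $\phi_i$.

Let $X=X_{\phi_i}$. For $j<i$, the word ${}^gw_j$ has length at most
$\ell$ and has its letters in $\Phi_i$. So its outputs lie in $C$, and
the members of its solutions lie in $\B^{(i)}$.

Now let $j\ge i$. By \eqref{eq-word} and induction, ${}^gw_j$ is made
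of blocks equal to ${}^gw_i$, with at most one letter between
consecutive blocks, and it begins and ends with a block. Each block
contains the letter $\phi_i$, because its set of letters is
${}^g\Phi_i=\Phi_i$. We apply Lemma~\ref{lem-words}(3) to an
occurrence of $\phi_i$ in the last block. This shows that every output
of ${}^gw_j$ agrees on $X$ with a member of $C$.

We have now shown that every member of $\A_4$ agrees on $X$ with a
member of $C$. In particular this holds for every letter of every
${}^gw_j$.

It remains to treat $a_l$, $b_l$ and $c_l$ in a solution of ${}^gw_j$
with $j\ge i$. These functions involve only the first $l$ letters.
Either $l\le\ell$, or $\phi_i$ occurs among the last $2\ell+1$ of
those letters. By Lemma~\ref{lem-words}(3), the three functions thus
agree on $X$ with members of a solution of a segment of ${}^gw_j$ of
length at most $2\ell+1$. By Lemma~\ref{lem-words}(2) we may replace
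the letters of this segment by members of $C$ without changing the
restrictions to $X$. This completes the proof, since the constants
$c_0$ belong to $\B^{(i)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-expanders}]
Let $K$ be the kernel of the translation action of $\Lambda$ on $\A$,
and put $G_n=\Lambda/K$. This action has finite orbits, so $G_n$ is
residually finite. We have $gK=g'K$ if and only if
${}^gF={}^{g'}F$ for all $F\in\A$. By \eqref{eq-state} this is
equivalent to $\sigma_\A(g)=\sigma_\A(g')$. We may therefore identify
$G_n$ with $\sigma_\A(\Lambda)\subseteq V_\A$, compatibly with right
multiplication.

Put $Y_i=\sigma_\A(X_{\phi_i})$. By Proposition~\ref{prop-finite}, for
$x\in X_{\phi_i}$ the point $\sigma_\A(x)$ is determined by
$\sigma_{\B^{(i)}}(x)$. Hence $Y_i$ is a finite orbit for the action
controlled by $\phi_i$. The space $\Out(w_i)|_{X_{\phi_i}}$ consists
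of $L$-valued functions which factor through $Y_i$, so
\eqref{eq-large} gives $n|Y_i|\ge i+1$. Thus $|Y_i|\to\infty$.

If $y\in Y_i$ and $\gamma\in\Gamma_j$, then $y\bullet\gamma=ys$ for
some $s\in S$. By convexity of the squared norm, $\|f-P_jf\|^2$ is at
most the sum on the right side of the asserted inequality. The theorem
now follows from Proposition~\ref{prop-gap} with $k=0$.
\end{proof}

To combine the groups $G_n$ we use two embedding theorems. By Wilson
\cite{wil}, every countable residually finite group embeds in a
residually finite group on two generators. By Higman \cite{hig}, every
group with countably many generators and a recursively enumerable set
of defining relations embeds in a finitely presented group.

\begin{thm}
\label{thm-main}
There are a residually finite group on two generators and a finitely
presented group, neither of which has a coarse embedding into any
Banach space of nontrivial type. In particular, neither embeds
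coarsely into a uniformly convex Banach space.
\end{thm}

\begin{proof}
Let $E$ have nontrivial type, and let $n\ge\max\{n_0,n(E)\}$. Suppose
that $H$ is a countable group with a homomorphism $\Lambda\to H$.
Suppose also that for each $i$ we have a finite orbit $Z_i$ of a
controlled action on some $V_\B$, and a map $\rho_i\colon Z_i\to H$,
such that
\begin{enumerate}
\item[(a)] $\rho_i(z\bullet\gamma)\in\rho_i(z)S$ whenever $\gamma$
lies in a factor of $\Gamma$;
\item[(b)] every fiber of $\rho_i$ has at most $|Z_i|/|Y_i|$ points.
\end{enumerate}
We claim that there is no coarse embedding $h\colon H\to E$.

Otherwise, let $D$ be a positive bound for $\|h(xs)-h(x)\|$ with
$x\in H$ and $s\in S$, and put $f=h\circ\rho_i$. By (a) and
Proposition~\ref{prop-gap}, $\|f-\bar f\|^2\le64D^2|Z_i|$. So at least
half of the points $z\in Z_i$ satisfy $\|f(z)-\bar f\|\le12D$. The
images of these points under $\rho_i$ form a set of at most $N$
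elements, where
\[
N=\bigl|\{x^{-1}y:\|h(x)-h(y)\|\le24D\}\bigr|<\infty .
\]
By (b) we get $|Y_i|\le2N$ for all $i$, a contradiction.

Taking $Z_i=Y_i$ shows that no countable group containing $G_n$ embeds
coarsely into $E$. The group $\bigoplus_{n\ge n_0}G_n$ is countable
and residually finite, and Wilson's theorem gives the first example.

For the second example we observe that the construction is effective.
A finite system is specified by a finite set of coordinates, their
parents, and their initial values. Whether two of its members agree on
$\Lambda$, or on $X_\phi$ for a control $\phi$ in the system, is
decided by listing a finite orbit. Hence the translates of a control,
the relation $\sim$ and the numbers $\delta(w,\phi)$ are computable.
Taking the first admissible choice at every step, we can compute
$\phi_i$, $w_i$ and $\B^{(i)}$ from $n$ and $i$.

Put $Z_i=\sigma_{\B^{(i)}}(X_{\phi_i})$, a computable finite
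$\Gamma$-orbit. For $z\in Z_i$ and $\gamma$ in a factor of $\Gamma$,
join $z$ to $z\bullet\gamma$ by an edge. Label this edge by the
element of $S$ through which $\gamma$ acts at $z$, namely $\gamma$
itself or, for $\gamma=t\in T$, the pair
$(t(z_{\phi_i},\cdot\,),t)$. Each label is its own inverse and is the
same in both directions. Let $\widetilde G_n$ be the quotient of
$\Lambda$ by the labels of all closed paths based at
$\sigma_{\B^{(i)}}(1)$, for all $i$. These relations are recursively
enumerable, uniformly in $n$.

Reading labels along paths from the base point gives well-defined maps
$\rho_i\colon Z_i\to\widetilde G_n$ satisfying (a). The label of a
closed path is an element $x\in X_{\phi_i}$ with
$\sigma_{\B^{(i)}}(x)=\sigma_{\B^{(i)}}(1)$. By
Proposition~\ref{prop-finite} we then have
$\sigma_\A(x)=\sigma_\A(1)$, so $x$ is trivial in $G_n$. Thus
$\widetilde G_n$ maps onto $G_n$. The composition of $\rho_i$ with
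this map is a $\Gamma$-equivariant map from $Z_i$ onto $Y_i$. Its
fibers all have the same size, which gives (b).

By Higman's theorem, the free product of the groups $\widetilde G_n$
embeds in a finitely presented group. The claim applies to this group
for every $E$.
\end{proof}

\begin{rem}
The case of Hilbert space already shows that $G_n$ is a residually
finite non-exact group for large $n$. The first such groups were
obtained by Osajda \cite{osa:rf}, using graphical small cancellation.
\end{rem}

\begin{rem}
The sequence of expanders which excludes a space $E$ depends on $E$
through $n$. We do not claim that a single bounded-degree sequence in
our groups works for all $E$, and the construction does not produce
super-expanders of large girth. Nontrivial type is used only in
Lemma~\ref{lem-pauli}. That lemma fails for $\ell^1$, so the argument
does not reach arbitrary spaces of finite cotype.
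\end{rem}

\section{Applications to crossed products}
\label{appl}

Let $H$ be a finitely generated group, acting on $\ell^\infty(H)$ by
right translation, and let $E$ be a nonzero complex Banach space. The
finitely supported sections of the semidirect product bundle
$\ell^\infty(H)\times H$ act on $\ell^2(H;E)$ by
\[
\Bigl(\sum_s(f_s,s)\,\xi\Bigr)(x)=\sum_sf_s(x)\,\xi(xs).
\]
We write $\ell^\infty(H)\times_EH$ for the closure of this algebra in
the operator norm. For $E=\C$ it is the reduced crossed product, and
in general its norm dominates the reduced norm.

The Fourier coefficients $f_s$ are matrix entries, so they extend to
contractive maps from $\ell^\infty(H)\times_EH$ to $\ell^\infty(H)$.
The ideal $c_0(H)$ of the unit fiber therefore gives rise to two
closed ideals $J_E\subseteq K_E$. The first is the closure of the
finitely supported sections with values in $c_0(H)$. The second
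consists of all elements whose Fourier coefficients lie in $c_0(H)$.
Its elements are called \emph{ghosts}. For $E=\C$, the ideal $K_E$ is
the kernel of
\[
\ell^\infty(H)\times_rH\longrightarrow
\bigl(\ell^\infty(H)/c_0(H)\bigr)\times_rH ,
\]
and $J_\C=K_\C$ if and only if $H$ is exact \cite{rw,oz}. So the
equality $J_E=K_E$ is the analogue of exactness for the norm defined
by $E$. We show that for one group it fails throughout the class of
spaces of nontrivial type. The idempotent which witnesses this is the
one used for Hilbert space in \cite{hls}.

\begin{thm}
\label{thm-ghost}
Let $H$ be the residually finite group constructed in
Theorem~\ref{thm-main}. For every nonzero complex Banach space $E$ of
nontrivial type, $K_E$ contains an idempotent which does not belong
to $J_E$.
\end{thm}

\begin{proof}
Choose $n\ge\max\{n_0,n(E)\}$, and regard $G_n$ as a subgroup of $H$.
Since $H$ is infinite, we can choose $g_i\in H$ such that the sets
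$g_iY_i$ are pairwise disjoint. Identify $\ell^2(g_iY_i;E)$ with
$\ell^2(Y_i;E)$ by left translation. Let $R$ act on each of these
summands as $W$, and let $Q$ act on each as $f\mapsto\bar f$. Let both
operators be zero on the remaining coordinates.

The operator $R$ is a bounded scalar matrix whose $(x,y)$ entry
vanishes unless $x^{-1}y\in S^4$. So it comes from a finitely
supported section. Proposition~\ref{prop-gap} gives
\[
\|R^k-Q\|\le16\cdot2^{-k}\qquad\text{for all }k\ge1,
\]
and hence the idempotent $Q$ belongs to $\ell^\infty(H)\times_EH$. Its
nonzero entries equal $1/|Y_i|$ on the finite block
$g_iY_i\times g_iY_i$. Since $|Y_i|\to\infty$, we have $Q\in K_E$.

Finally, $J_E$ is the closure of the scalar matrices with finitely
many nonzero entries. Each such matrix annihilates the constant
functions on $g_iY_i$ for large $i$, whereas $Q$ fixes them. Thus $Q$
has distance at least $1$ from $J_E$.
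\end{proof}

\end{document}
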